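# Solving Reachability in Space Proportional to the Size of an Excluded Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is open whether reachability in $n$-vertex digraphs can be decided in polynomial time and $O(n^{1-\epsilon})$ space. Such bounds are known for grid, planar and minor-free digraphs. They rest on separators, and some require an embedding or a decomposition as part of the input.

For every $\epsilon>0$ we give one deterministic polynomial-time algorithm that works on all digraphs. If a graph $H$ is not a minor of the underlying graph of the input, the algorithm uses $O((|V(H)|+|E(H)|)\,n^{\epsilon})$ bits. It is not given $H$, and the exponent of its running time does not depend on $H$. Up to a factor $O(n^\epsilon)$, the space is therefore $h^2$ for digraphs with no $K_h$ minor, $g$ for genus $g$, and $w$ for treewidth $w$. A polynomial improvement in the dependence on $H$ would settle the general question.

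The proof is elementary and uses neither separators nor the structure theory of graph minors. It extends to excluded directed minors and to exact distances.

## 1 Introduction

In the reachability problem we are given a digraph with $n$ vertices and two of its vertices $s$ and $t$. We must decide whether a directed path leads from $s$ to $t$. The problem is complete for NL, so the resources it needs measure the power of nondeterminism in small space.

Breadth-first search is fast but keeps a mark for every vertex. Savitch's algorithm [Sav] needs only $O(\log^2 n)$ bits but takes time $n^{O(\log n)}$. Wigderson [Wig] asked whether polynomial time can be combined with space $O(n^{1-\epsilon})$ for some $\epsilon>0$. The best known space bound in polynomial time is $n/2^{\Theta(\sqrt{\log n})}$, due to Barnes, Buss, Ruzzo and Schieber [BBRS]. It is essentially optimal for jumping automata [EPA]. Recent work matches it with catalytic memory but does not lower it [CDKMR].

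Progress has come one class at a time. For planar digraphs, Imai et al. [INPVW] obtained space $O(n^{1/2+\epsilon})$, and Asano et al. [AKNW] obtained $\tilde O(n^{1/2})$. For grid digraphs, Ashida and Nakagawa [AN] reached $\tilde O(n^{1/3})$, and Jain and Tewari [JT23] reached $O(n^{1/4+\epsilon})$. Layered planar digraphs need only $O(n^\epsilon)$ [CT17].

For wider classes the published algorithms usually need help. Chakraborty et al. [CPTVY] use space $\tilde O(n^{2/3}g^{1/3})$ when given an embedding of genus $g$. They use space $\tilde O(n^{2/3})$ for a fixed excluded minor when given a suitable decomposition. For constant genus this was improved to $\tilde O(n^{1/2})$ [GJT]. For treewidth $w$, space $O(w\log n)$ suffices when a tree decomposition is given [JT19]. The decomposition that Izumi and Otachi [IO] compute in sublinear space has width $O(w\sqrt n\log n)$.

In this paper we treat all these classes, with arbitrarily large parameters, by one algorithm that needs no help. Write $\|H\|=|V(H)|+|E(H)|$.

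**Theorem 1.1 (Main Theorem).** *For every $\epsilon>0$ there is a deterministic polynomial-time algorithm that decides reachability in every $n$-vertex digraph $G$, and outputs a path if there is one. If $H$ is any graph that is not a minor of the underlying graph of $G$, the algorithm uses $O(\|H\|\,n^\epsilon)$ bits of space. The polynomial and the implied constant depend only on $\epsilon$.*

**Corollary 1.2.** *The algorithm obeys the following space bounds.*

| Underlying graph | Space |
|---|---|
| no $K_h$ minor | $O(h^2n^\epsilon)$ |
| embeds in a surface of Euler genus $g$ | $O((g+1)\,n^\epsilon)$ |
| treewidth $w$ | $O((w+1)\,n^\epsilon)$ |
| crossing number $\chi$ | $O((\sqrt\chi+1)\,n^\epsilon)$ |
| every $q$-vertex subgraph has a balanced separator of size $O(q^\beta)$, for fixed $0<\beta<1$ | $O(n^{\beta+\epsilon})$ |

In particular, planar and grid digraphs need space $O(n^\epsilon)$. More generally, Wigderson's question has a positive answer for all digraphs that exclude some minor of size $n^{1-\delta}$, for any fixed $\delta>0$.

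We do not answer the question for all digraphs, but the dependence on $H$ cannot be improved without doing so. Every $n$-vertex graph excludes the edgeless graph on $n+1$ vertices. Hence a bound $O(\|H\|^{1-\delta}n^\epsilon)$ with $\epsilon<\delta$ would answer it.

The obstruction we find is directed. For a graph $J$, a *$J$-crown* in $G$ consists of:

- pairwise disjoint vertex sets $X_a$, for $a\in V(J)$, each spanned by an out-tree;
- distinct vertices $z_e$, for $e\in E(J)$, outside these sets, such that both $X_a$ and $X_b$ have an edge into $z_e$ when $e=ab$.

For complete $J$ this is a directed minor model of the crown of Kreutzer and Tazari [KT], with the edges reversed.

**Theorem 1.3.** *Let $J$ have $m\ge1$ edges, minimum degree at least $2$ and maximum degree $\Delta$. If $G$ contains no $J$-crown, the same algorithm uses $O(m\Delta^3n^\epsilon)$ bits.*

The method also gives exact distances. For planar digraphs the published space bound for this task is $O(n^{1/2+\epsilon})$ [CT15].

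**Theorem 1.4.** *Fix $\epsilon>0$ and $c$. For edge weights in $\{0,1,\dots,n^c\}$, distances and shortest paths can be computed in deterministic polynomial time and $O(\|H\|\,n^\epsilon)$ bits. Here $H$ is as in Theorem 1.1, and the polynomial and the constant depend only on $\epsilon$ and $c$.*

A separator-based algorithm stores a mark for each element of a separator, or of a pseudoseparator as in [JT23]. We instead store a few directed walks, which we call a *blocker*. A walk may be long, but it is named by a short list of paths that can be recomputed at a smaller distance scale. A blocker need not disconnect the graph. It only has to make certain searches small, so that they can be handled recursively.

We build a blocker by repeatedly finding a search that is still large and blocking one of its walks. A potential function chooses the walk so that walks found in different rounds rarely meet. If this goes on for many rounds, the walks contain every small graph as a minor. So it stops early.

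Several ingredients have precedents. The recursion on path length follows [Sav, BBRS], and searches of geometrically growing size appear in [BR]. Thorup [Tho] used directed paths as separators. Our potential is of Erdős–Selfridge type [ES]. Minors have been extracted from flows with few intersections in [BLR, KL], and from expanders in [CN, KN]. Our version uses dependent random choice [FS] and the local lemma, which was applied to routing in [LRS]. For distances we use portals as in [Tho], reweighting as in [KS], and a variant of the smoothing of [RHMGZ].

Section 2 fixes notation. Section 3 defines path systems and the searches that run on them. Section 4 constructs blockers and bounds their size. Section 5 gives the recursive search and proves it correct. Section 6 deduces the results on reachability, and Section 7 treats distances.

## 2 Preliminaries

The input is read-only, the output is write-only, and space is the number of working bits. The input digraph is $G=(V,E)$, with $V=\{1,\dots,n\}$ and $n\ge2$. We ignore loops and keep only a lightest copy of parallel edges. Walks and paths are directed, and paths do not repeat vertices. Logarithms have base 2. "First" always refers to a fixed lexicographic order.

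Fix a positive integer $d$ and put
$$k=\lfloor n^{1/d}\rfloor+1,\qquad \kappa=\lceil n^{1/d^2}\rceil,\qquad K_j=(5\kappa)^j .$$
Then $k^d>n$ and $\kappa^{d^2}\ge n$. Both $k$ and $K_d$ are $O(n^{1/d})$. Implied constants may depend on $d$, but never on $H$ or $J$.

**Lemma 2.1.** *For every nonempty graph $H$ there is a graph $J$, with all degrees $2$ or $3$ and at most $3\|H\|$ edges, such that every digraph with a $J$-crown has $H$ as a minor of its underlying graph.*

*Proof.* Replace each vertex $a$ of $H$ by a cycle of length $\max(3,\deg a)$, and attach the edges at $a$ to distinct vertices of that cycle. The resulting graph $J$ has the stated degrees and size, and it has $H$ as a minor. Given a $J$-crown, add each $z_e$ to one of its two sets. This gives a minor model of $J$. ∎

We use the following form of the Lovász local lemma. It follows from [AS, Lemma 5.1.1] by giving each event the weight twice its probability.

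**Lemma 2.2.** *Consider finitely many events, each determined by a subset of a family of independent random variables. Call two events related if their subsets intersect. If for every event the probabilities of the related events, including itself, sum to at most $1/4$, then with positive probability none of the events occurs.*

## 3 Path systems

**Definition 3.1.** A *path system of radius $\ell$* is a partial map $\mathcal P$ that assigns to a pair $(u,v)$ a path from $u$ to $v$. It must be defined whenever $G$ has such a path with at most $\ell$ edges. An *evaluator* for $\mathcal P$ takes $(u,v,i)$ and returns the $i$th vertex of $\mathcal P(u,v)$, or reports that there is none.

Fix a path system $\mathcal P$. A *piece* is a vertex of $G$, an edge of $G$, or a subpath of some $\mathcal P(u,v)$. A subpath is named by $u$, $v$ and two positions. So there are at most $n^5$ pieces, and each has a name of $O(\log n)$ bits.

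A *route* is a nonempty sequence of pieces, each starting where the previous one ends. Its *size* is the number of pieces. A route $R$ traces a walk, whose vertex set we denote by $V(R)$. It *avoids* a set $S$ if $V(R)\cap S=\emptyset$. The *trivial route* at $u$ is the single piece $u$. We write concatenation by juxtaposition.

A route of size $q$ is stored in $O(q\log n)$ bits, and its walk can be read using the evaluator. Every subpath of a piece is a piece. Hence every subwalk of a route of size $q$ is traced by a route of size at most $q$.

### 3.1 Explorers

An explorer searches from a vertex while avoiding a given set. It may stop once it has found a prescribed number of vertices.

**Definition 3.2.** An *explorer of order $j$* assigns to each $S\subseteq V$ and $u\notin S$ a list $L_j(u,S)$ of routes such that:

- **(E1)** Each route starts at $u$, avoids $S$, and has size at most $K_j$.
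- **(E2)** There are at most $k^j$ routes, and their ends are distinct.
- **(E3)** If there are fewer than $k^j$ routes, their ends include the end of every route that starts at $u$, avoids $S$, and has size at most $\kappa$.

We call $u$ *heavy for $S$* if $L_j(u,S)$ has exactly $k^j$ routes.

The lists are never stored. A *query* specifies $u$, $v$ and a membership test for $S$. It returns the route of $L_j(u,S)$ that ends at $v$, if there is one. Heaviness can be tested with $n$ queries.

Listing only the trivial route gives an explorer of order $0$. For an explorer of order $d$ no vertex is heavy, since $k^d>n$. So the conclusion of (E3) always holds at order $d$.

## 4 Blockers in a digraph

Throughout this section we fix $1\le j\le d$ and an explorer of order $j-1$. The word "heavy" refers to this explorer. Put $N=k^{j-1}$.

**Definition 4.1.** Let $X,S_0\subseteq V$. A *blocker for $X$ over $S_0$* is a sequence of routes $R_1,\dots,R_T$ such that:

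- each $R_r$ starts in $X$, avoids $S_0$, and has size at most $K_{j-1}$;
- no vertex of $X\setminus S_T$ is heavy for $S_T$, where $S_T=S_0\cup V(R_1)\cup\dots\cup V(R_T)$.

### 4.1 Constructing a blocker

The following procedure either finds a blocker or finds $kN$ vertices reachable from $X$.

**Algorithm 1: Block$(X,S_0)$.** For $r=1,2,\dots$ do the following.

1. Let $x_r$ be the first vertex of $X\setminus S_{r-1}$ that is heavy for $S_{r-1}$. If there is none, return $R_1,\dots,R_{r-1}$.
2. Let $F_r$ be the set of the $N$ ends of $L_{j-1}(x_r,S_{r-1})$. For $v\in F_r$, let $P_r(v)$ be the route in this list that ends at $v$. If $|F_1\cup\dots\cup F_r|\ge kN$, stop and report an *overflow*.
3. For a piece $\pi$, let $c_r(\pi)$ be the fraction of $v\in F_r$ for which $P_r(v)$ shares a vertex with $\pi$. Set $R_r=P_r(v)$ and $S_r=S_{r-1}\cup V(R_r)$ for the first $v\in F_r$ that minimizes
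$$\Phi_r=\sum_{\pi\text{ avoids }S_r}\ \prod_{i\le r}\bigl(1+c_i(\pi)\bigr).$$

Let $T$ be the number of rounds that complete step 3. Since $x_r\in S_r\setminus S_{r-1}$, we have $T\le n$. If there is no overflow, the result is a blocker.

Let $c(r,r')$ be the probability that $P_r(v)$ and $P_{r'}(v')$ share a vertex, where $v\in F_r$ and $v'\in F_{r'}$ are independent and uniform.

**Lemma 4.2.** *Put $\Lambda=5K_{j-1}\log n$. For every $r'\le T$ we have $\sum_{r<r'}c(r,r')\le\Lambda$.*

*Proof.* Let $\Phi_0\le n^5$ be the number of pieces that avoid $S_0$. Suppose that $v$ were chosen uniformly in step 3. A piece $\pi$ that avoids $S_{r-1}$ would avoid $S_r$ with probability $1-c_r(\pi)$. Its expected term in $\Phi_r$ is therefore its term in $\Phi_{r-1}$ multiplied by $1-c_r(\pi)^2$. So the minimizing choice gives $\Phi_r\le\Phi_{r-1}$.

It follows that every piece $\pi$ avoiding $S_{r'-1}$ satisfies $\prod_{r<r'}(1+c_r(\pi))\le n^5$. Since $1+x\ge2^x$ on $[0,1]$, we get
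$$\sum_{r<r'}c_r(\pi)\le5\log n .$$
Each route $P_{r'}(v')$ consists of at most $K_{j-1}$ pieces, and all of them avoid $S_{r'-1}$. Sum the inequality over these pieces and average over $v'$. ∎

The argument needs the pieces to form a fixed family of polynomial size. This is why routes are made from $\mathcal P$, which does not depend on the set being avoided.

### 4.2 The size of a blocker

We now show that a long run of Algorithm 1 produces a crown.

**Lemma 4.3.** *Let $J$ have $m\ge1$ edges, minimum degree at least $2$ and maximum degree $\Delta$. If $T\ge2^{22}\,m\Delta^3k^3\Lambda$, then $G$ contains a $J$-crown.*

*Proof.* We first select rounds whose sets $F_r$ overlap well. We then assign one of these rounds at random to each vertex of $J$.

*Selecting rounds.* Put $\gamma=1/(32\Delta)$ and $\theta=\gamma/(2k)$. Call an ordered pair $(r,r')$ *poor* if $|F_r\cap F_{r'}|<\theta N$. Let $U=F_1\cup\dots\cup F_T$ and $q=|U|/N$. None of these rounds overflowed, so $q\le k$.

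Choose $v\in U$ uniformly, and let $I=\{r\le T:v\in F_r\}$. Let $Y$ be the number of poor pairs in $I\times I$. Then $\mathbb E|I|=T/q$ and $\mathbb EY\le T^2\theta/q$. Hence
$$\mathbb E\bigl[\,|I|^2-Y/\gamma\,\bigr]\ \ge\ \frac{T^2}{q^2}-\frac{T^2}{2kq}\ \ge\ \frac{T^2}{2k^2}.$$
Fix an outcome that attains this bound. It satisfies $|I|\ge T/(2k)$ and $Y\le\gamma|I|^2$.

*The random assignment.* Make the following choices independently. For each $a\in V(J)$, choose $r(a)\in I$ uniformly. For each $e\in E(J)$, choose a uniformly random linear order of $U$.

For $e=ab$, let $A_e$ be the event that $(r(a),r(b))$ is poor. Then $\Pr[A_e]\le\gamma$. If $A_e$ does not occur, let $v_e$ be the earliest element of $F_{r(a)}\cap F_{r(b)}$ in the order chosen for $e$. Put
$$P_{a,e}=P_{r(a)}(v_e),\qquad P_{b,e}=P_{r(b)}(v_e).$$

Now take edges $e\ne f$ and vertices $a\ne b$ with $a\in e$ and $b\in f$. Let $B_{a,e,b,f}$ be the event that neither $A_e$ nor $A_f$ occurs and that $P_{a,e}$ and $P_{b,f}$ share a vertex. We identify this event with $B_{b,f,a,e}$.

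Condition on values of $r(\cdot)$ for which neither pair is poor. Then $v_e\in F_{r(a)}$ and $v_f\in F_{r(b)}$ are independent, and each takes any given value with probability at most $1/(\theta N)$. So the conditional probability of $B_{a,e,b,f}$ is at most $\theta^{-2}c(r(a),r(b))$.

By Lemma 4.2, $\sum_{r,r'\in I}c(r,r')\le|I|+2\Lambda|I|\le3\Lambda|I|$. Since $r(a)$ and $r(b)$ are independent and uniform,
$$\Pr[B_{a,e,b,f}]\ \le\ \frac{3\Lambda}{\theta^2|I|}\ \le\ \frac{3\cdot2^{13}\Delta^2k^3\Lambda}{T}\ \le\ \frac1{128\,m\Delta}.$$

Each event is determined by the choices made at one or two edges and at their endpoints. At most $4\Delta$ edges of $J$ share an endpoint with these edges. Each such edge is involved in one event of type $A$ and at most $4m$ events of type $B$. So the events related to any given event have total probability at most
$$4\Delta\left(\frac1{32\Delta}+\frac{4m}{128\,m\Delta}\right)=\frac14 .$$
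By Lemma 2.2 we may fix an outcome in which no event occurs. Then all the routes $P_{a,e}$ are defined, and
$$V(P_{a,e})\cap V(P_{b,f})=\emptyset\qquad\text{whenever }a\ne b\text{ and }e\ne f.\tag{1}$$

*The crown.* Let $e=ab$. The vertex $b$ lies in another edge $f$, and $P_{b,f}$ starts at $x_{r(b)}$. By (1), $P_{a,e}$ does not contain $x_{r(b)}$. Likewise $P_{b,e}$ does not contain $x_{r(a)}$.

Both walks end at $v_e$. Let $z_e$ be the earliest vertex of $P_{a,e}$ that lies on $P_{b,e}$. Let $X_{a,e}$ and $X_{b,e}$ be the vertex sets of the two walks before their first visits to $z_e$. These sets are disjoint, they contain $x_{r(a)}$ and $x_{r(b)}$ respectively, and each has an edge into $z_e$.

Put $X_a=\bigcup_{e\ni a}X_{a,e}$. Every vertex of $X_a$ is reachable from $x_{r(a)}$ inside $X_a$. By (1) and the previous paragraph, the sets $X_a$ are pairwise disjoint.

Finally, $z_e$ lies on both walks of $e$. If $f\ne e$ and $a'\in f$, then $a'$ differs from at least one end of $e$, so $z_e\notin V(P_{a',f})$ by (1). Hence the vertices $z_e$ are distinct and lie outside all the sets $X_a$. ∎

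We collect the properties of Algorithm 1 in one statement.

**Theorem 4.4.** *Given membership tests for $X$ and $S_0$, Algorithm 1 returns a blocker or reports an overflow. It uses polynomially many steps, tests, evaluator calls and queries of order $j-1$. Apart from these calls it uses $O((T+1)K_d\log n)$ bits. If $G$ has no $J$-crown, with $J$ as in Lemma 4.3, then $T=O(m\Delta^3k^3K_d\log n)$.*

*Proof.* Store only the vertices $x_r$ and the routes $R_r$. They determine every $S_r$, so $F_r$, $P_r(v)$ and $c_r(\pi)$ can be recomputed by queries. In step 3, compare the integers $N^r\Phi_r$. They have $O(r\log n)$ bits and can be accumulated one piece at a time. The last assertion is Lemma 4.3. ∎

## 5 Algorithm to explore a digraph

We now build an explorer of order $j$ from an explorer of order $j-1$.

### 5.1 Description of the algorithm Explore

Given $S$ and $u\notin S$, the algorithm defines lists of routes $A_0,A_1,\dots,A_\kappa$. The list $A_t$ will reach every vertex that can be reached from $u$ with $t$ pieces while avoiding $S$. These lists are too long to store. Each is represented by a short *record*, from which it can be enumerated without using the earlier lists.

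**Algorithm 2: Explore$(j,u,S)$.** Let $A_0$ consist of the trivial route at $u$. For $t=0,\dots,\kappa-1$ do the following.

1. Run Block$(X,S\cup\{u\})$, where $X$ is the set of ends of $A_t$. For each $x_r$, let $Q_r$ be the first route of $A_t$ that ends at $x_r$.
2. Suppose that Block overflows in round $r$. For each of the first $k^j$ vertices $v\in F_1\cup\dots\cup F_r$, output $Q_iP_i(v)$, where $i$ is least with $v\in F_i$. Then stop.
3. Otherwise let the new record be $(Q_1,R_1),\dots,(Q_T,R_T)$, and discard the old record. Put $B=\{u\}\cup V(R_1)\cup\dots\cup V(R_T)$. Let $Q(u)$ be the trivial route. For every other $y\in B$, let $Q(y)$ be the first route that ends at $y$ and consists of some $Q_r$ followed by a prefix of $R_r$.
4. Define $A_{t+1}$ to consist of all routes of the following two forms, where $y\in B$ and $\pi$ is a piece avoiding $S$:
   - (i) $Q(y)\,\pi$;
   - (ii) $Q(y)\,(y,x)\,P\,\pi$, where $(y,x)\in E$, $x\notin S\cup B$, and $P\in L_{j-1}(x,S\cup B)$.

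After the loop, output the first route of $A_\kappa$ to each of its ends, in the order of the ends. Stop early if $k^j$ routes have been output.

The output is the list $L_j(u,S)$.

### 5.2 Proof of correctness of Explore

**Lemma 5.1.** *Algorithm 2 defines an explorer of order $j$.*

*Proof.* Property (E2) holds by construction. Every route that is built starts at $u$ and avoids $S$.

By induction, routes in $A_t$ have size at most $1+4tK_{j-1}$. Indeed, forming $Q(y)$ adds at most $K_{j-1}$ pieces to a route of $A_t$, and step 4 adds at most $K_{j-1}+2$ more. Hence every output route, including those of step 2, has size at most $1+4\kappa K_{j-1}\le K_j$. This proves (E1).

If an overflow occurs, exactly $k^j$ routes are output and (E3) holds vacuously. Suppose that none occurs. Let $W_0=\{u\}$. For $t\ge1$, let $W_t$ be the set of ends of routes from $u$ that avoid $S$ and have size at most $t$. We show by induction that the ends of $A_t$ include $W_t$. For $t=\kappa$ this gives (E3).

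The claim is clear for $t=0$. It holds for $t=1$ by form (i) with $y=u$. Now let $1\le t<\kappa$, and consider a route from $u$ that avoids $S$ and has size at most $t+1$. After padding with one-vertex pieces, write it as $Z\pi$, where $Z$ has size $t$. Let $v$ be the end of $Z$.

If $v\in B$, then $Q(v)\pi$ belongs to $A_{t+1}$. Otherwise let $y$ be the last vertex of the walk $Z$ that lies in $B$. It exists because $u\in B$. Let $x$ be the next vertex of the walk.

The prefix of $Z$ up to $x$ shows that $x\in W_t$, so $x\in X$ by induction. Also $x\notin S\cup B$. Since Block returned a blocker, $x$ is not heavy for $S\cup B$.

The part of $Z$ from $x$ to $v$ avoids $S\cup B$ and has size at most $\kappa$. By (E3) at order $j-1$, some route $P\in L_{j-1}(x,S\cup B)$ ends at $v$. Thus $Q(y)\,(y,x)\,P\,\pi$ belongs to $A_{t+1}$, and it has the same end as $Z\pi$. ∎

**Lemma 5.2.** *A query of order $d$ with $S=\emptyset$ can be answered with $n^{O(d)}$ steps and evaluator calls. If $G$ has no $J$-crown, with $J$ as in Lemma 4.3, it uses $O(m\Delta^3n^{5/d}\log^2n)$ bits in addition to the space of one evaluator call.*

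*Proof.* A query of order $j$ runs Algorithm 2 and keeps only the requested route.

To enumerate $A_{t+1}$ from its record, loop over $y$, $x$, the end of $P$, and $\pi$. Each candidate needs at most one query of order $j-1$. This also provides the membership test for $X$ in the next iteration. Membership in an avoided set is tested by reading the routes stored by the active calls.

By Theorem 4.4, one call makes $n^{O(1)}$ steps, evaluator calls and queries of order $j-1$, with an absolute constant in the exponent. The recursion has depth $d$, which gives the time bound.

A call stores at most two records, a constant number of other routes, and the workspace of Block. By Theorem 4.4 this takes
$$O(m\Delta^3k^3K_d^2\log^2n)=O(m\Delta^3n^{5/d}\log^2n)$$
bits. Each query finishes before the next query of the same order begins. So at most $d+1$ calls are active at any time. ∎

## 6 Solving reachability

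An explorer of order $d$ enlarges the radius of a path system.

**Lemma 6.1.** *An evaluator for a path system $\mathcal P$ of radius $\ell$ yields an evaluator for a path system $\mathcal P'$ of radius $\kappa\ell$, within the bounds of Lemma 5.2.*

*Proof.* Given $(u,v)$, query $L_d(u,\emptyset)$ for a route to $v$. If there is none, leave $\mathcal P'(u,v)$ undefined.

Otherwise shorten the walk of that route to a path. Start at the last occurrence of $u$. Repeatedly take one step along the walk and jump to the last occurrence of the vertex reached. Let $\mathcal P'(u,v)$ be the resulting path. Its $i$th vertex can be found with a constant number of pointers into the walk.

Suppose that $G$ has a path from $u$ to $v$ with at most $\kappa\ell$ edges. Cut it into at most $\kappa$ parts with at most $\ell$ edges each. Replace each part by the path of $\mathcal P$ with the same ends. This gives a route of size at most $\kappa$. No vertex is heavy at order $d$, so $\mathcal P'(u,v)$ is defined by (E3). ∎

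*Proof of Theorems 1.1 and 1.3.* Take $d=\lceil6/\epsilon\rceil$. The vertices and edges of $G$ form a path system of radius $1$. Applying Lemma 6.1 a total of $d^2$ times gives a path system of radius at least $n$. It assigns a path to $(s,t)$ exactly when $t$ is reachable from $s$.

The running times of the $d^2$ levels multiply, giving $n^{O(d^3)}$ on every digraph. Their space bounds add. If $G$ has no $J$-crown, the total is
$$O(m\Delta^3n^{5/d}\log^2n)=O(m\Delta^3n^\epsilon).$$
The algorithm makes no use of $J$. This proves Theorem 1.3, and Theorem 1.1 follows by Lemma 2.1. ∎

*Proof of Corollary 1.2.* The first row follows from $\|K_h\|\le h^2$.

By Euler's formula, $K_h$ embeds in a surface of Euler genus $g$ only if $\binom h2\le3(h-2+g)$, for $h\ge3$. So a graph on such a surface excludes $K_h$ for some $h=O(\sqrt{g+1})$.

A cubic expander on $q$ vertices has treewidth $\Omega(q)$ [GM]. For large $q$ it has crossing number $\Omega(q^2)$ [Lei]. Taking minors does not increase treewidth. A graph with a cubic minor contains a subdivision of that minor, so its crossing number is at least as large. We may therefore take $H$ to be a cubic expander with $q=O(w+1)$ or $q=O(\sqrt\chi+1)$, respectively.

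In the last row, recursive separation gives treewidth $O(n^\beta)$. ∎

## 7 Computing distances

Write $w(Z)$ for the weight of a walk or route $Z$, and $\operatorname{dist}$ for weighted distance. Call a weighting *polynomial* if its weights are positive rationals whose numerators and common denominator are at most $n^{O(1)}$. Constants in this section may depend on that exponent. We assume that $n$ exceeds a sufficiently large constant.

Call a procedure *efficient* if it runs in polynomial time and $O(\|H\|\,n^{8/d}\log^2n)$ bits. A constant number of efficient procedures can be composed efficiently, by recomputing their inputs on demand.

### 7.1 Approximate distances

**Lemma 7.1.** *For a polynomial weighting, there is an efficient procedure that computes the weight $\operatorname{est}(u,v)$ of a path from $u$ to $v$ with*
$$\operatorname{dist}(u,v)\le\operatorname{est}(u,v)\le(1+O(1/k))\operatorname{dist}(u,v).$$
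*It returns $\infty$ if there is no path.*

*Proof.* Scale the weights to positive integers bounded by $W$. Fix a path system and an integer $D\ge1$, and put $\eta=D/(kK_d)$. Allow only pieces of weight at most $D$. These pieces are closed under taking subpaths, so Sections 4 and 5 apply to them.

We strengthen (E3) as follows.

- **(E3′)** If $u$ is not heavy for $S$, then for every route $Z$ from $u$ that avoids $S$ and has size at most $\kappa$, the list $L_j(u,S)$ has a route with the same end and weight at most $w(Z)+K_j\eta$.

This holds vacuously at order $0$. For $j\ge1$ we make two changes to Algorithm 2. First, whenever it selects the first route of a list to a given end, it selects a lightest one. Let $\lambda_t(y)$ be the least weight of a route in $A_t$ that ends at $y$.

Second, we enlarge the record before discarding the old one. Consider a position $p$ on the walk of $R_r$ whose vertex $y$ is an end of $A_t$. Put
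$$g(p)=\lambda_t(y)-w(R_r\text{ up to }p).$$
Then $|g(p)|\le K_dD=kK_d^2\eta$. For every integer $i$ with $|i|\le kK_d^2$, find the earliest such position with $g(p)\le i\eta$, if there is one. Store this position and a lightest route of $A_t$ to its vertex. We call these stored routes *portals*.

For $y\in B\setminus\{u\}$, let $Q(y)$ now be a lightest route to $y$ that consists of some $Q_r$ or portal, followed by the subwalk of $R_r$ from the corresponding position. The size bounds in Lemma 5.1 are unchanged.

Suppose that $y$ is an end of $A_t$ and occurs at position $p$ of $R_r$. The portal for $i=\lceil g(p)/\eta\rceil$ lies at a position $p'\le p$ with $g(p')\le g(p)+\eta$. Following $R_r$ from $p'$ to $p$ shows that
$$w(Q(y))\le\lambda_t(y)+\eta.\tag{2}$$
This inequality also holds for $y=u$.

We claim that every route $Z$ from $u$ that avoids $S$ and has size at most $t$ ends at a vertex $v$ with
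$$\lambda_t(v)\le w(Z)+t(1+K_{j-1})\eta.$$
Use the induction in the proof of Lemma 5.1. Replacing the prefix up to $y$ by $Q(y)$ costs the previous error plus $\eta$, by (2). Replacing the part from $x$ to $v$ by $P$ costs at most $K_{j-1}\eta$, by (E3′) at order $j-1$. The edge $(y,x)$ and the last piece are kept. This proves the claim. Since $\kappa(1+K_{j-1})\le K_j$, property (E3′) follows.

The records grow by a factor $O(kK_d^2)$, so queries remain efficient.

In Lemma 6.1, run the explorer for every power of two $D\le2\kappa nW$ and keep the lightest route found. Let $Z$ be a route of size at most $\kappa$ between distinct vertices. Some $D$ satisfies $w(Z)\le D<2w(Z)$. For this $D$ we obtain a route of weight at most
$$w(Z)+K_d\eta\le(1+2/k)\,w(Z).$$
Shortening a walk does not increase its weight.

After $i$ applications of the lemma, every path with at most $\kappa^i$ edges is therefore matched within a factor $(1+2/k)^i$ by the path system. Take $i=d^2$. ∎

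### 7.2 Exact distances

Put $\rho=1/\lceil n^{1/(3d)}\rceil$. For large $n$, Lemma 7.1 gives $\operatorname{est}\le(1+\rho^2)\operatorname{dist}$. We restrict attention to the vertices reachable from $s$, which Theorem 1.1 identifies.

**Lemma 7.2.** *For a polynomial weighting, there is an efficiently computable function $\phi$ with $\phi(s)=0$ such that:*

- *$w'(u,v)=w(u,v)+\phi(u)-\phi(v)$ is a polynomial weighting;*
- *the distances from $s$ under $w'$ are at most $\sqrt\rho$ times those under $w$.*

*Proof.* Put $f_0(v)=\operatorname{est}(s,v)$ and
$$f_{i+1}(v)=\min_u\bigl\{f_i(u)+(1+(i+1)\rho)\operatorname{est}(u,v)\bigr\}.$$
Then $f_i(s)=0$ and $f_i(v)\ge\operatorname{dist}(s,v)$. Let $\alpha_i=(2\rho)^i\max_vf_0(v)$. We show that, as long as $i\rho\le1$,
$$f_i(v)\le f_i(u)+(1+i\rho)\operatorname{dist}(u,v)+\alpha_i\qquad\text{for all }u,v.\tag{3}$$

This is clear for $i=0$. For the induction step, define $\psi$ in the same way as $f_{i+1}$, but with $\operatorname{dist}$ in place of $\operatorname{est}$. By the triangle inequality,
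$$\psi(v)\le\psi(u)+(1+(i+1)\rho)\operatorname{dist}(u,v).$$
Let $u$ attain the minimum that defines $\psi(v)$. Since $\psi(v)\le f_i(v)$, inequality (3) gives $\operatorname{dist}(u,v)\le\alpha_i/\rho$. Hence
$$\psi(v)\le f_{i+1}(v)\le\psi(v)+2\rho^2\cdot\alpha_i/\rho=\psi(v)+\alpha_{i+1}.$$
The last two displays give (3) for $i+1$.

The weighting is polynomial, so for some constant $I$ the value $\alpha_I$ is at most $\rho$ times the least weight. Every edge then satisfies
$$f_I(v)-f_I(u)\le(1+(I+1)\rho)\,w(u,v).$$
Put $\phi=(1-(I+2)\rho)f_I$. Then $\phi(v)-\phi(u)\le(1-\rho)\,w(u,v)$, so $w'$ is positive. Its numerators and common denominator remain polynomially bounded.

The new distance to $v$ is
$$\operatorname{dist}(s,v)-\phi(v)\le(I+2)\rho\operatorname{dist}(s,v)\le\sqrt\rho\,\operatorname{dist}(s,v).$$
Only a constant number of efficient procedures have been composed. ∎

*Proof of Theorem 1.4.* Take $d=\lceil9/\epsilon\rceil$. Replace each weight $w$ by $nw+1$. A path has fewer than $n$ edges, so an old distance equals the new distance divided by $n$ and rounded down.

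Apply Lemma 7.2 a constant number of times, until all distances from $s$ are less than $1$. The integer distance to $v$ is then the sum of the values $\phi(v)$ from all these applications, rounded up.

Finally, the weights $nw+1$ are positive. A shortest path can therefore be traced backwards from $t$ along edges on which the distance from $s$ increases by exactly the edge weight. ∎

## 8 Conclusion

We have bounded the space needed for reachability in polynomial time by the size of a smallest excluded minor, up to a factor $n^\epsilon$. One algorithm achieves this for every digraph, and it never computes an embedding, a separator or a decomposition.

Wigderson's question remains open in general. By Theorem 1.1, the remaining inputs are those whose underlying graphs contain every graph of size $n^{1-o(1)}$ as a minor. Expanders are such graphs, and on them a blocker may need almost linearly many walks. Handling them seems to require a way to block large reachable sets that have short descriptions.

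It is also open whether the factor $n^\epsilon$ can be made polylogarithmic while keeping the dependence on $H$. Each level of our recursion costs a polynomial factor in time, so the present algorithm can afford only a constant number of levels.
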